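\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\En{\mathcal{E}}
\def\Var{{\rm Var}}
\def\Cov{{\rm Cov}}
\def\e{\varepsilon}

\begin{document}

\title{Liouville first passage percolation: geodesic length exponent stays away from 1 down to zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give each vertex $v$ of a planar box of side length $N$ the weight $e^{\gamma\eta(v)}$, where $\eta$ is a discrete Gaussian free field. We prove that with probability tending to $1$, simultaneously for all $\gamma\in(0,\infty]$, every geodesic whose endpoints are at Euclidean distance $r$ has at least $c\,r\,(r/\log N)^{c\min\{\gamma^{4/3},1\}}$ vertices, where $c>0$ is universal. Thus the length exponent is larger than $1$ at every temperature, uniformly as the temperature goes to zero. The case $\gamma=\infty$ covers the branches of the minimal spanning tree of the field. The scale $\log N$ is optimal up to a power of $\log\log N$. We also prove that geodesics for log-correlated Gaussian fields have length exponent larger than $1$ in every dimension $d\ge2$ and for every $\gamma\in(0,\infty)$.
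\end{abstract}

\section{Introduction}

Put $V_N=[0,N]^2\cap\Z^2$, and let $\eta_N$ be the discrete Gaussian free field (DGFF) on $[-N,2N]^2\cap\Z^2$ with Dirichlet boundary conditions. Its covariance is the Green function of simple random walk killed on the boundary. For a nearest-neighbor path $P$, write $|P|$ for its number of vertices and $\|P\|$ for the Euclidean distance between its endpoints.

For $\gamma\in(0,\infty)$, a \emph{$\gamma$-geodesic} in $V_N$ is a path which minimizes $\sum_{v\in P}e^{\gamma\eta_N(v)}$ among the paths in $V_N$ with the same endpoints. These are the geodesics of Liouville first passage percolation (FPP) at temperature $1/\gamma$. An \emph{$\infty$-geodesic} is a self-avoiding path each of whose sub-paths minimizes $\max_{v}\eta_N(v)$ in the same sense. Limits of $\gamma$-geodesics as $\gamma\to\infty$ are $\infty$-geodesics. So are the branches of any minimal spanning tree of $V_N$ for the edge weights $\eta_N(u)\vee\eta_N(v)$. We use the same terms for other boxes and other fields.

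Ding and Zhang \cite{DZ19} proved that for each sufficiently small $\gamma$ there is $\alpha>0$ such that, with high probability, all $\gamma$-geodesics with $\|P\|\ge\kappa N$ satisfy $|P|>N^{1+\alpha}$. Our main result covers all temperatures and all distances at once, with an exponent that does not degenerate at low temperatures.

\begin{theorem}\label{Thm.main}
There exist universal constants $c,\alpha_*\in(0,1)$ such that, with
$$\alpha(\gamma):=\alpha_*\min\{\gamma^{4/3},1\},$$
$$
\lim_{N\to\infty}\P\left(|P|\ge c\,\|P\|\Big(\frac{\|P\|}{\log N}\Big)^{\alpha(\gamma)}\ \mbox{ for all }\gamma\in(0,\infty]\mbox{ and all $\gamma$-geodesics $P$ in }V_N\right)=1 .
$$
\end{theorem}

In particular, macroscopic geodesics have at least $N^{1+\alpha(\gamma)-o(1)}$ vertices, even if $\gamma$ depends on $N$ and on the field. We deduce Theorem~\ref{Thm.main} from a non-asymptotic estimate.

\begin{theorem}\label{Thm.tail}
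There exist universal constants $c,\alpha_*\in(0,1)$ and $C>0$ such that for all positive integers $N,r,n$ with $n\le r/10$,
$$
\P\left(\begin{array}{c}\mbox{for some $\gamma\in(0,\infty]$, some $\gamma$-geodesic $P$ in $V_N$}\\ \mbox{has }\|P\|\ge r\mbox{ and }|P|<c\,\|P\|\,n^{\alpha(\gamma)}\end{array}\right)\le CNe^{-r/n}.
$$
\end{theorem}

To obtain Theorem~\ref{Thm.main}, apply this to each power of two $r\in[10\log N,2N]$, with $n=\lfloor r/(10\log N)\rfloor$. The failure probabilities sum to $o(1)$, and $n\ge\|P\|/(40\log N)$ when $r\le\|P\|<2r$. For $\|P\|\le20\log N$, the bound $|P|\ge\|P\|$ suffices after decreasing $c$.

Our second result removes the restriction to the plane. For $d\ge2$, fix a smooth radial function $k\ge0$ on $\R^d$, supported in the unit ball, with $\int k^2=1$. Let $W$ be a white noise on $\R^d\times(0,\infty)$, and define the log-correlated field
\begin{equation}\label{Eq.psi}
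\psi_{r,n}(x):=\int_r^n\!\!\int_{\R^d}k\Big(\frac{x-y}t\Big)\,t^{-(d+1)/2}\,W(dy,dt),\qquad 1\le r\le n .
\end{equation}
Its variance is $\log(n/r)$. Let $Q(\gamma)>0$ be the planar distance exponent of \cite{DGw23a}, recalled in Section~\ref{Sect.Q}.

\begin{theorem}\label{Thm.highd}
Let $d\ge2$ and $\gamma\in(0,\infty)$. Let $\varphi_N$ be a random field on $[0,N]^d\cap\Z^d$ which can be coupled with $\psi_{1,N}$ so that $\max_v|\varphi_N(v)-\psi_{1,N}(v)|/\log N\to0$ in probability. Then $\gamma Q(\gamma)<1$, and there is $c_d>0$, depending only on $d$ and $k$, such that for
$\alpha=c_d\min\{1,(\gamma^{-1}-Q(\gamma))^4\}$ and every $\kappa\in(0,1)$,
$$
\lim_{N\to\infty}\P\left(|P|>N^{1+\alpha}\ \mbox{ for all $\gamma$-geodesics $P$ of $\varphi_N$ with }\|P\|\ge\kappa N\right)=1 .
$$
\end{theorem}

\begin{remark}
In Theorem~\ref{Thm.main}, $\log N$ cannot be replaced by $(\log N)^{1-\e}$ at any temperature. Indeed, Proposition~\ref{Prop.straight} finds straight geodesics of length $\log N/(\log\log N)^3$.
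\end{remark}

\begin{remark}
We prove no upper bound on the length exponent, so we do not show that the order $\gamma^{4/3}$ is optimal as $\gamma\to0$. Also, the exponent in Theorem~\ref{Thm.highd} tends to $0$ as $\gamma\to\infty$. Our proof of uniformity uses planarity, and we leave the zero temperature case open for $d\ge3$.
\end{remark}

\subsection{Related works}

The argument of \cite{DZ19} shows that paths of length exponent close to $1$ have weight exponent at least close to $1$. It therefore needs a distance exponent strictly below $1$. For small $\gamma$ this is supplied by Ding and Goswami \cite{DGo19}, with a gain of order $\gamma^{4/3}/\log(1/\gamma)$. Gwynne and Pfeffer \cite{GP19} obtained it on an intermediate interval of parameters, and they gave an upper bound on the length exponent which is $1+O(\gamma)$ as $\gamma\to0$. Ang \cite{Ang19} compared the discrete and continuum models. See \cite{Imp26} for a recent strict improvement of the distance bounds of \cite{GP19}.

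The closest work is that of Fan and Goswami \cite{FG22}. For each fixed $\gamma\in(0,\infty)$, they proved that planar Liouville quantum gravity (LQG) geodesics have dimension larger than $1$, and that geodesics of a mollified continuum field have length exponent larger than $1$. Their constants depend on $\gamma$, and their gain is $e^{-C/\gamma^2}$ as $\gamma\to0$. Theorem~\ref{Thm.main} is uniform up to $\gamma=\infty$, has a polynomial gain at high temperatures, and is proved for the lattice field without any tightness result. Like \cite{FG22}, we count straight runs as Aizenman and Burchard do \cite{AB99}, and we create shortcuts by a Cameron--Martin shift, an idea found in Miller and Qian \cite{MQ20}. For i.i.d.\ weights, the roughness of the planar minimal spanning tree is due to Aizenman, Burchard, Newman and Wilson \cite{ABNW99}.

The balance between slope and gain behind the power $4/3$ comes from \cite{DGo19}. Related polygonal constructions and chaining bounds appear in \cite{LS89,DW23,OPW25}. The use of a uniform flow on a tree of sub-paths is taken from \cite{DZ19}. Exponential metrics in dimension $d\ge3$ are studied in \cite{DGZ23,CHZ25}; we know of no earlier super-linear bound on the length of their geodesics.

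\subsection{Notation convention}

We write $\|\cdot\|$ for the Euclidean norm and $B(x,r)$ for the closed Euclidean ball. A lattice path is also regarded as a polygonal curve. A \emph{square} is a lattice translate of some $V_n$. For a square $\Lambda$, we denote by $3\Lambda$ the concentric square with three times its side length. Thus $\eta_N$ is the Dirichlet DGFF on $3V_N$.

\subsection{Convention for constants and parameters}

Constants $c,C>0$ may change from line to line. Unless stated otherwise they depend only on $d$ and on the fixed kernel $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its failure probability decays faster than every power of $n$. We put
$$L_n:=(\log n)^{2/3}.$$
Polynomially many centered Gaussian variables of bounded variance are w.o.p.\ all at most $L_n$ in absolute value.

\subsection{Outline of the proof}

We first consider macroscopic geodesics in a square of side length $n$, and ask only for a probability close to $1$.

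Section~\ref{Sect.low} treats $\gamma\ge\gamma_0$. A geodesic running along a thin tube crosses many small rectangles in the long direction. A circuit around one of them can be assembled from $320$ crossings of \emph{congruent} rectangles. We therefore compare only identically distributed random variables, and need no information about their common law. After taking the logarithm of the weight and dividing by $\gamma$, a bounded shift of the field makes the circuit a shortcut, however large $\gamma$ is. A decoupling inequality from Section~\ref{Sect.prelim} then shows that straight runs occur on fewer than half of the scales.

Section~\ref{Sect.high} treats $\gamma\le\gamma_0$. We show that paths with at most $n^{1+\alpha}$ vertices have weight at least $n^{1-C\gamma\alpha^{1/4}}$, by a union bound over single branches of a binary tree. We also construct paths of weight $n^{1-c\gamma^{4/3}}$. Comparing the two gives $\alpha\ge c\gamma^{4/3}$.

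Section~\ref{Sect.renorm} derives Theorem~\ref{Thm.tail} by one step of coarse-graining. Section~\ref{Sect.highd} proves Theorem~\ref{Thm.highd}. The lower bound on weights holds in every dimension, and a duality between the LQG metrics of a field and of its negative provides the cheaper paths.

\section{Preliminaries on the Gaussian fields}\label{Sect.prelim}

\subsection{Comparison and decoupling}

From now on $\eta$ denotes the DGFF on all of $\Z^2$, with $\eta(0)=0$. Let $\En(f)=\frac14\sum_{\{u,v\}}(f(u)-f(v))^2$, where the sum is over edges, and let $\En_\Lambda$ be the same sum over the edges of $\Lambda$. For finitely supported $\mu$ of total mass zero,
\begin{equation}\label{Eq.var}
\Var\langle\mu,\eta\rangle=-\sum_{x,y}\mu(x)\mu(y)\mathfrak a(x-y)=\sup\big\{\langle\mu,f\rangle^2: f\mbox{ finitely supported},\ \En(f)\le1\big\}.
\end{equation}
Here $\mathfrak a(x)=\frac2\pi\log\|x\|+{\rm const}+O(\|x\|^{-2})$ is the potential kernel \cite[Theorem 4.4.4]{LL10}. Let $\F_U$ be the $\sigma$-field generated by the differences $\eta(u)-\eta(v)$, $u,v\in U$. The law of the differences is invariant under lattice symmetries, and the geodesics in a square $\Lambda$ are determined by $\F_\Lambda$.

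For finitely supported $f$ and an event $A$ depending only on differences, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{Eq.CM}
\P(\eta+f\in A)\ge e^{-\En(f)}\,\P(\eta\in A)^2 .
\end{equation}
The same holds for a Dirichlet DGFF when $f$ vanishes on the boundary. Next, for every function $f$ on a square $\Lambda$ there is $\tilde f$, supported in the interior of $3\Lambda$, such that
\begin{equation}\label{Eq.ext}
\tilde f-f\mbox{ is constant on }\Lambda\quad\mbox{and}\quad\En(\tilde f)\le C\En_\Lambda(f).
\end{equation}
To see this, subtract the mean of $f$, extend to $3\Lambda$ by reflection, multiply by a Lipschitz cutoff, and use the Poincar\'e inequality.

\begin{lemma}\label{Lem.compare}
Let $\Lambda$ be a square, let $A\in\F_\Lambda$, and let $\eta^\circ$ be the Dirichlet DGFF on $3\Lambda$.

(a) $\P(\eta^\circ\in A)\le C\,\P(A)^{1/2}$.

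(b) For each $\delta>0$ there is $\delta'>0$, depending only on $\delta$, such that $\P(A\cap B)\ge\delta'$ whenever $B\in\F_{\Z^2\setminus3\Lambda}$ and $\P(A),\P(B)\ge\delta$.
\end{lemma}

\begin{proof}
By the Markov property, $\eta=\eta^\circ+H$ on $3\Lambda$, where $H$ is the harmonic extension of the boundary values, and $\eta^\circ$ is independent of the differences of $\eta$ off the interior of $3\Lambda$. Let $n$ be the side length of $\Lambda$. The variance of the increment of $H$ along an edge of $\Lambda$ is a mixed difference, in $x$ and in $y$, of $-\E_x\mathfrak a(S-y)$, where $S$ is the point at which the walk from $x$ hits $\partial(3\Lambda)$ \cite[Proposition 4.6.2]{LL10}. The difference in $y$ is $O(1/n)$ and is harmonic in $x$, so the mixed difference is $O(1/n^2)$. Hence $\E\,\En_\Lambda(H)\le C$.

For deterministic $f$, put $p(f)=\P(\eta^\circ+f\in A)$. By \eqref{Eq.CM} and \eqref{Eq.ext},
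$$p(f')\ge e^{-C\En_\Lambda(f-f')}p(f)^2 .$$
Taking $f=0$ and $f'=H$ gives (a). For (b), choose $C$ so that $H$ lies in $G=\{f:\En_\Lambda(f)\le C/\delta\}$ with probability at least $1-\delta/2$. Some $f\in G$ has $p(f)\ge\delta/2$, so $p\ge c(\delta)$ on all of $G$. Therefore $\P(A\cap B)=\E[p(H)1_B]\ge c(\delta)\delta/2$.
\end{proof}

\begin{lemma}\label{Lem.decouple}
If $\Lambda_1,\dots,\Lambda_m$ are disjoint squares of arbitrary sizes and $A_i\in\F_{\Lambda_i}$, then
$$\P(A_1\cap\dots\cap A_m)\le\prod_{i=1}^m\P(A_i)^c .$$
\end{lemma}

\begin{proof}
We use the following form of the Brascamp--Lieb inequality \cite[Theorem 1]{CDP15}. Suppose that $X_1,\dots,X_m$ are jointly Gaussian centered vectors, and that
$\Var\sum_i\langle\mu_i,X_i\rangle\le p\sum_i\Var\langle\mu_i,X_i\rangle$ for all vectors $\mu_i$. Then $\E\prod_if_i(X_i)\le\prod_i(\E f_i(X_i)^p)^{1/p}$ for all $f_i\ge0$.

Let $\mu_i$ have mass zero and support in $\Lambda_i$, and put $\sigma_i^2=\Var\langle\mu_i,\eta\rangle$. Given $f$ with $\En(f)\le1$, let $\tilde f_i$ be the extension \eqref{Eq.ext} of $f|_{\Lambda_i}$. Then
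$$
\Big|\sum_i\langle\mu_i,f\rangle\Big|=\Big|\sum_i\langle\mu_i,\tilde f_i\rangle\Big|\le C\sum_i\sigma_i\,\En_{\Lambda_i}(f)^{1/2}\le C\Big(\sum_i\sigma_i^2\Big)^{1/2}.
$$
By \eqref{Eq.var}, the hypothesis holds with a universal $p$.
\end{proof}

\subsection{Coupling with the white noise field}

Let $\mathsf h$ be the continuum whole-plane GFF, with covariance singularity $-\log\|x-y\|$ and with average zero on the unit circle. Let $\mathsf h^*_\delta$ be its convolution with the heat kernel at time $\delta^2/2$. Put $\beta=\sqrt{2/\pi}$. Comparisons of the following type are known, see \cite{DGo19,Ang19}.

\begin{lemma}\label{Lem.couple}
(a) W.o.p., $\|\nabla\psi_{1,n}\|\le L_n$ on $[-n,2n]^d$.

(b) For $d=2$, there are a coupling and a random constant $Z$ such that w.o.p.\ $|\eta-\beta\psi_{1,n}-Z|\le L_n$ on $V_n$.

(c) Identify a two-dimensional plane in $\R^d$ with $\R^2$. There is a coupling such that w.o.p.\ $|\psi_{1,n}(nz)-\mathsf h^*_{1/n}(z)|\le L_n$ for all $z\in\R^2$ with $\|z\|\le10$.
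\end{lemma}

\begin{proof}
The first and second derivatives of $\psi_{1,n}$ have bounded variance. Hence (a) follows from the inequalities of Dudley and Borell--Tsirelson on unit cubes. In the same way, for (b) and (c) it is enough to bound the pointwise variance of the difference.

Say that a Gaussian field $X$ with stationary increments has spectral density $S$ if $\Var(X(x)-X(0))=\int|e^{ip\cdot x}-1|^2S(p)\,dp$. Two such fields can be built from one white noise so that the increments of their difference have variance at most $4\|\sqrt S-\sqrt{S'}\|_{L^2}^2$. Let $\Phi$ be the restriction of $k*k$ to the plane, and $\hat\Phi$ its radial Fourier transform. The densities of $\beta^{-1}\eta$, of $\psi_{1,\infty}$ on the plane, and of $\mathsf h^*_{1/n}(\cdot/n)$ are respectively
$$
\frac{1_{[-\pi,\pi]^2}(p)}{4\pi(2-\cos p_1-\cos p_2)},\qquad
\frac1{4\pi^2\|p\|^2}\int_{\|p\|}^\infty u\hat\Phi(u)\,du,\qquad
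\frac{e^{-\|p\|^2/2}}{2\pi\|p\|^2}.
$$
Since $\Phi(0)=1$, each is $(1+O(\|p\|^2))/(2\pi\|p\|^2)$ near $0$, and each is integrable away from $0$. So their square roots differ by functions in $L^2$. The increments of $\psi_{n,\infty}$ over distances $O(n)$ have bounded variance, and (b) follows. In (c) no additive constant is needed, since the averages of both fields over $\|z\|\le1$ have bounded variance.
\end{proof}

On the event in (a), any curve $\Gamma\subseteq[0,n]^d$ between two distinct vertices yields a lattice path $P$ in $[0,n]^d$ between them with
\begin{equation}\label{Eq.lattice}
\sum_{v\in P}e^{\gamma\psi_{1,n}(v)}\le Ce^{C\gamma L_n}\int_\Gamma e^{\gamma\psi_{1,n}} .
\end{equation}
Indeed, take $P$ among the corners of the unit cubes that meet $\Gamma$. Near each such cube, $\Gamma$ has length at least $1/2$.

\section{Straight runs of geodesics at low temperatures}\label{Sect.low}

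Here we prove the following proposition for the field $\eta$.

\begin{prop}\label{Prop.low}
For every $\gamma_0>0$ there exist $\alpha_0,c_0>0$ such that the following holds with probability tending to $1$ as $n\to\infty$. For all $\gamma\in[\gamma_0,\infty]$, every $\gamma$-geodesic $P$ in $V_n$ with $\|P\|\ge n/10$ has $|P|\ge c_0n^{1+\alpha_0}$.
\end{prop}

Write $T=1/\gamma\in[0,T_0]$, where $T_0=1/\gamma_0$. For a finite set of vertices $A$, define
$$F_T(A):=T\log\sum_{v\in A}e^{\eta(v)/T},\qquad F_0(A):=\max_{v\in A}\eta(v).$$
Every sub-path of a $\gamma$-geodesic minimizes $F_T$. The function $F_T$ is increasing in $A$, and adding a constant to $\eta$ adds the same constant to $F_T$. Moreover,
\begin{equation}\label{Eq.F}
F_T\Big(\bigcup_{i=1}^mA_i\Big)\le\max_iF_T(A_i)+T\log m,\qquad|F_T(A)-F_{T'}(A)|\le|T-T'|\log|A| .
\end{equation}
The second bound holds because $\partial_TF_T(A)$ is the entropy of a probability measure on $A$.

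\subsection{Blocking a tube}

A \emph{frame} consists of a center $z\in\Z^2$, a unit vector $u$, and a size $s\ge100$. It assigns the coordinates $(t_1,t_2)$ to the point $z+s(t_1u+t_2u^\perp)$. In these coordinates let $R=[-5,5]\times[-1,1]$, and call $[-1000,1000]\times[-1,1]$ the \emph{tube} of the frame. A \emph{crossing} of a rectangle is a lattice path which stays within one lattice unit of it and contains a curve in it joining its two short sides.

The frame is \emph{$T$-blocked} if some lattice circuit $\Gamma\subseteq\{30\le|t_1|\vee|t_2|\le50\}$ surrounds $R$ and satisfies
$$F_T(\Gamma)+1<F_T(\pi)\quad\mbox{for every crossing $\pi$ of }R .$$
This event belongs to $\F_{\Lambda(z,s)}$, where $\Lambda(z,s)=(z+[-75s,75s]^2)\cap\Z^2$.

\begin{lemma}\label{Lem.block}
There is $p=p(T_0)>0$ such that every frame is $T$-blocked with probability at least $p$, for every $T\in[0,T_0]$.
\end{lemma}

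\begin{proof}
The curve $|t_1|\vee|t_2|=40$ contains $m=320$ points with integer coordinates in the frame. Move each to a nearest vertex of $\Z^2$. Center at these vertices rectangles $R_1,\dots,R_m$, which are alternately translates of $R_0:=R$ and of its rotation by $\pi/2$. Consecutive rectangles form a cross, so their crossings intersect. The union of any crossings of $R_1,\dots,R_m$ therefore contains a circuit around $R$ lying in $\{34\le|t_1|\vee|t_2|\le46\}$.

Let $\bar\eta_i$ be the average of $\eta$ over the vertices in $R_i$, and put
$$Z_i:=\min\{F_T(\pi):\pi\mbox{ is a crossing of }R_i\}-\bar\eta_i .$$
Each $R_i$ is the image of $R_0$ under a lattice symmetry, so $Z_0,\dots,Z_m$ have the same law. Choose $q$ with $\P(Z_0>q)\le\frac1{2m}\le\P(Z_0\ge q)$, and set
$$A=\{Z_0\ge q\},\qquad B=\{Z_i\le q\mbox{ for all }1\le i\le m\}.$$
Then $\P(B)\ge1/2$. For $\Lambda=(z+[-6s,6s]^2)\cap\Z^2$ we have $A\in\F_\Lambda$ and $B\in\F_{\Z^2\setminus3\Lambda}$. By Lemma~\ref{Lem.compare}(b), $\P(A\cap B)\ge c$. By \eqref{Eq.var}, $\Var(\bar\eta_i-\bar\eta_0)\le C$. So for a universal $M$, the event $A\cap B\cap\{\max_i\bar\eta_i\le\bar\eta_0+M\}$ has probability at least $c/2$. On this event, \eqref{Eq.F} gives a circuit $\Gamma$ with
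$$F_T(\Gamma)\le F_T(\pi)+M+T_0\log m\quad\mbox{for every crossing $\pi$ of }R .$$
Now add a function that equals $M+T_0\log m+2$ on $\Lambda$, vanishes outside $3\Lambda$, and has energy at most $C(T_0)$. The frame becomes $T$-blocked, and \eqref{Eq.CM} completes the proof.
\end{proof}

The next lemma is deterministic. Some care is needed because the circuit may leave $V_n$.

\begin{lemma}\label{Lem.shortcut}
Consider a frame with $2000s\le n$. Suppose that a $(1/T)$-geodesic $P$ in $V_n$ contains a curve in the tube joining its short sides. Then the frame is not $T'$-blocked for any $T'\ge0$ with $|T-T'|\le1/(4\log n)$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ is a $T'$-blocking circuit. Since $|\Lambda(z,s)|\le n^2$, \eqref{Eq.F} gives $F_T(\Gamma)<F_T(\pi)$ for every crossing $\pi$ of $R$.

Work in the coordinates of the frame. The solid square $\bar V=[0,n]^2$ has side length at least $2000$ in these coordinates, and it contains points $p_-,p_+$ of the two short sides of the tube. Shrinking $\bar V$ towards their midpoint, we find a square of diameter $500$ inside $\bar V$ that contains this midpoint. Hence $\bar V$ contains a point $p_0$ with $|t_1|\le500$ and $|t_2|\ge175$. Say $t_2\ge175$. The triangle $p_-p_+p_0$ contains $[-60,60]\times\{60\}$, and so does $\bar V$.

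Take a sub-curve $P'\subseteq[-60,60]\times[-1,1]$ of $P$ which joins the lines $t_1=\pm60$ and meets them only at its ends. Let $P''\subseteq P'$ join the short sides of $R$ within $R$. Let $\Omega$ be the closed part of $[-60,60]^2$ above $P'$. It is a Jordan region, and $\Omega\subseteq\bar V$ by convexity. Its boundary consists of four arcs: $P''$, the two components of $P'\setminus P''$, and $\partial\Omega\setminus P'$. The circuit $\Gamma$ separates the first arc from the last. Therefore an arc of $\Gamma$ inside $\Omega$ joins the two components of $P'\setminus P''$.

We may take the ends of this arc to be vertices, since $\Gamma$ and $P$ are lattice paths. The arc is a path in $V_n$ whose value of $F_T$ is at most $F_T(\Gamma)$. The sub-path of $P$ with the same ends contains a crossing of $R$, so its value is strictly larger. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop.low}}

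Let $K$ be a large integer depending on $T_0$. Put $\ell_j=K^{-j}n/10$, and let $J$ be the largest integer with $\ell_J\ge1$.

\medskip\noindent{\bf Step 1. The tree.} We associate with $P$ a tree of depth $J$. A node at depth $j$ is a sub-curve from a point $a$ to a point $b$, with $\|a-b\|=\ell_j$, contained in $B(a,\ell_j)$. The root is an initial part of $P$. Given a node at depth $j<J$, set $x_0=a$, and let $x_{i+1}$ be its first point after $x_i$ at distance $\ell_{j+1}$ from $x_i$, as long as there is one. If $x_D$ is the last point obtained, the children are the $D$ sub-curves between consecutive points.

Since $\|x_D-b\|<\ell_{j+1}$, we have $D\ge K$. Call the node \emph{straight} if $D=K$. Every point $y$ of a straight node satisfies $\|a-y\|+\|y-b\|\le(1+3/K)\ell_j$. It therefore lies within $2\ell_j/\sqrt K$ of the line through $a$ and $b$.

We will show that with probability tending to $1$, for all the geodesics in question, every branch has fewer than $J/2$ straight nodes. Send a unit flow from the root, dividing it equally among the children at each node. Each leaf then receives at most $K^{-J}(1+1/K)^{-J/2}$. The leaves are non-overlapping parts of $P$, so
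$$|P|\ge\ell_JK^J(1+1/K)^{J/2}\ge c_0n^{1+\alpha_0},\qquad\alpha_0=\frac{\log(1+1/K)}{2\log K}.$$

\medskip\noindent{\bf Step 2. Frames along a straight node.} Fix a branch, and a vertex $x\in V_n$ within distance $1$ of its leaf. Consider a straight node on it at depth $j<J$, so that $\ell_j\ge K$. Round its endpoints to $a',b'\in\ell_{j+1}\Z^2$. These points lie in $B(x,3\ell_j)$ and satisfy $\|a'-b'\|\ge\ell_j/2$. Given $x$ and $j$, there are at most $(7K)^4$ such pairs.

For each $(x,j,a',b')$, fix in advance at least $c\sqrt K$ frames of size $s=4\ell_j/\sqrt K$ with direction parallel to $b'-a'$. We take their centers within distance $1$ of the middle third of $[a',b']$ and at distance at least $\ell_j/20$ from $x$, and we make their squares $\Lambda(z,s)$ disjoint. For large $K$, the straight node crosses the tubes of all these frames. By Lemma~\ref{Lem.shortcut} none of them is $T'$-blocked, where $T'$ is $T$ rounded down to a multiple of $1/(4\log n)$.

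\medskip\noindent{\bf Step 3. The union bound.} The squares used at depth $j$ lie in $B(x,4\ell_j)\setminus B(x,\ell_j/40)$, so squares at different depths are also disjoint. We sum over $T'$, over $x$, over the set of depths of the straight nodes, and over the pairs $(a',b')$. Choose $K$ so large that $(7K)^4(1-p)^{c\sqrt K}\le K^{-6}/4$, where $c$ now includes the constant of Lemma~\ref{Lem.decouple}. By Lemmas~\ref{Lem.decouple} and \ref{Lem.block}, the probability that some branch has at least $J/2$ straight nodes is at most
$$
(1+4T_0\log n)(n+1)^2\,2^J\Big[(7K)^4(1-p)^{c\sqrt K}\Big]^{J/2}\le(1+4T_0\log n)(n+1)^2K^{-3J}.
$$
This tends to $0$ because $K^{J+1}>n/10$. \qed

\section{Weights of paths and geodesics at high temperatures}\label{Sect.high}

Throughout this section $\psi=\psi_{1,n}$.

\subsection{The field along a short path}

The next proposition holds in every dimension $d\ge2$. Part (b) is needed only in Section~\ref{Sect.highd}.

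\begin{prop}\label{Prop.short}
Let $\kappa\in(0,1)$, let $n$ be large depending on $\kappa$, and let $\tau\in[1/n,1]$. Set
$$\mathcal R(P):=C\Big(\sqrt\tau\log n+\tau^{-3/2}\log\frac{|P|}{\|P\|}+L_n\Big),$$
where $C$ does not depend on $\kappa$. With probability at least $1-1/n$, every self-avoiding lattice path $P$ in $[0,n]^d$ with $\|P\|\ge\kappa n$ satisfies the following.

(a) $\sum_{v\in P}e^{\gamma\psi(v)}\ge\frac1{10}\|P\|e^{-\gamma\mathcal R(P)}$ for all $\gamma>0$.

(b) Some vertex $x\in P$ has $\psi_{r,n}(x)\le\mathcal R(P)$ for all integers $1\le r\le n$.
\end{prop}

\begin{proof}
{\bf Step 1. A binary tree.} The root is $P$. Consider a node, that is, a sub-curve with endpoints $a,b$, and put $\ell=\|a-b\|$. If $\ell<10$, it is a leaf. Otherwise let $z$ be its first point equidistant from $a$ and $b$.
\begin{itemize}
\item If $\|a-z\|\le0.6\ell$, the children are the parts before and after $z$.
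\item Otherwise, the children are the part up to the first point at distance $0.6\ell$ from $a$, and the part after the last point at distance $0.6\ell$ from $b$.
\end{itemize}
In either case the endpoints of each child are at distance $(1+\theta^2)\ell/2$, for the same $\theta\in[0,\sqrt{0.2}]$. Moreover, these endpoints lie within $3\theta\ell$ of those of the corresponding half of $[a,b]$. Leaves have $\ell\ge5$. Assign to each leaf the first vertex in its interior; these vertices are distinct.

Follow a random branch by choosing a uniform child at each step, and denote by $\mathbf E$ the expectation over this choice only. Let $\theta_i$ be the value of $\theta$ at depth $i$. Put $\Theta_j=\sum_{i<j}\log(1+\theta_i^2)$, and let $\Theta$ be its value at the leaf. A leaf is reached with probability $e^{-\Theta}\ell/\|P\|\le10/\|P\|$. Hence $\mathbf Ee^\Theta\le|P|/\|P\|$, and
\begin{equation}\label{Eq.Theta}
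\mathbf E\Theta\le\log(|P|/\|P\|).
\end{equation}

\medskip\noindent{\bf Step 2. Increments along a branch.} The \emph{label} of a node is $(\hat\ell,\hat a,\hat b)$, where $\hat\ell$ is the largest power of two not exceeding $\ell$, and $\hat a,\hat b$ are the points of $\frac{\tau\hat\ell}{10d}\Z^d$ nearest to $a,b$. There are at most $n^C$ labels. Let $A$ be the average of $\psi$ over $[\hat a,\hat b]$. For a node which is not a leaf, put
$$X:=\tfrac12\big(A(\mbox{first child})+A(\mbox{second child})\big)-A,\qquad q:=1+\lfloor\theta/\tau\rfloor .$$
Given the label of the node and $q$, the labels of the two children have at most $(Cq)^{4d}$ possible values.

We can write $X=\int_0^1[\psi(f(u))-\psi(\tilde f(u))]\,du$. Here $f,\tilde f$ are linear on each half of $[0,1]$, have speed comparable to $\hat\ell$, and satisfy $\|f-\tilde f\|\le Cq\tau\hat\ell$. Thus $X=\iint G(y,t)t^{-(d+1)/2}W(dy,dt)$ with
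$$G(y,t)=\int_0^1\Big[k\Big(\frac{f(u)-y}t\Big)-k\Big(\frac{\tilde f(u)-y}t\Big)\Big]du .$$
The integrand is at most $Cq(1\wedge\tau\hat\ell/t)$ in absolute value. For fixed $y$ it vanishes outside a set of $u$ of measure $Ct/\hat\ell$. For fixed $u$ it vanishes outside a set of $y$ of volume $Ct^d$. Since $\int G^2\le\sup|G|\int|G|$, we get
$$t^{-d}\int G(y,t)^2dy\le Cq^2\tau\,\omega(t)^2,\qquad\omega(t):=\min\Big\{\frac t{\tau\hat\ell},\frac{\tau\hat\ell}t\Big\}^{1/2}.$$
Index these quantities by their depth on a branch, and put $S_j=\sum_{i<j}X_i$. The $\hat\ell_i$ decrease geometrically, so $\sum_i\omega_i(t)\le C$. Also $\int_0^\infty\omega_i(t)\,dt/t\le C$. For fixed labels, the Minkowski and Cauchy--Schwarz inequalities give
$$\Var S_j\le C\tau\int_0^\infty\Big(\sum_{i<j}q_i\omega_i(t)\Big)^2\frac{dt}t\le C\tau\sum_{i<j}q_i^2 .$$

The variable $S_j$ is determined by the labels of the nodes of the branch up to depth $j$ and of their siblings. Given $q_0,\dots,q_{j-1}$, these have at most $n^C\prod_i(Cq_i)^{4d}$ possible values as $P$ and the branch vary. For each of them,
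$$\P\Big(|S_j|>M\sqrt\tau\big(\log n+\textstyle\sum_iq_i^2\big)\Big)\le2n^{-cM^2}\prod_ie^{-cM^2q_i^2}.$$
For a large constant $M$, the sum over all $j$, $(q_i)$ and labels is at most $1/(2n)$. Note that $j\le C\log n$ and $q_i^2\le2+4\tau^{-2}\log(1+\theta_i^2)$. So with probability at least $1-1/(2n)$, for all paths, branches and depths,
\begin{equation}\label{Eq.S}
|S_j|\le C\sqrt\tau\log n+\lambda\Theta_j,\qquad\lambda:=C\tau^{-3/2}.
\end{equation}

\medskip\noindent{\bf Step 3. Conclusion.} Fix a large $C'=C'(\kappa)$. Consider a label, an integer $r\in[1,n]$ with $\hat\ell/C'\le r\le C'\hat\ell$, and a vertex $x\in B(\hat a,C'\hat\ell)$. Then $\Var(A-\psi_{r,n}(x))$ is bounded: the scales $t<r$ contribute $O(\int_0^r(t/\hat\ell)\,dt/t)$, and the others $O(\int_r^\infty(\hat\ell/t)^2dt/t)$. Hence w.o.p., for all such choices,
\begin{equation}\label{Eq.A}
|A-\psi_{r,n}(x)|\le L_n .
\end{equation}
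Taking $r=n$ gives $|A_0|\le L_n$ at the root. Taking $r=1$ gives $|A-\psi(v)|\le L_n$ at a leaf with vertex $v$.

By the definition of $X$, the process $A_j-S_j$ is a martingale under $\mathbf E$. Together with \eqref{Eq.Theta} and \eqref{Eq.S}, this shows that the vertex $v$ of the random leaf has $\mathbf E\psi(v)\ge-\mathcal R(P)$. No vertex has probability more than $10/\|P\|$, so (a) follows from Jensen's inequality.

The process $U_j=A_j-S_j+\lambda\mathbf E[\Theta\mid\mbox{first $j$ steps}]$ is also a martingale. Hence there is a branch along which it does not increase. Since $\Theta\ge\Theta_j$, \eqref{Eq.S} shows that on this branch
$$A_j\le U_j+C\sqrt\tau\log n\le A_0+\lambda\mathbf E\Theta+C\sqrt\tau\log n\quad\mbox{for all }j.$$
Let $x$ be the vertex of its leaf. It lies within $C\hat\ell_j$ of $\hat a_j$ for every $j$, and every $r\in[1,n]$ is within a factor $C'$ of some $\hat\ell_j$. Now \eqref{Eq.Theta} and \eqref{Eq.A} give (b).
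\end{proof}

\subsection{Construction of light paths}

Now let $d=2$. For $g>0$, call $\int_\Gamma(e^{g\psi}+e^{2g\psi})$ the \emph{$g$-weight} of a curve $\Gamma$. It bounds $\int_\Gamma e^{\gamma\psi}$ for all $\gamma\in[g,2g]$. The \emph{diamond} of a segment is the rhombus which has that segment as a diagonal and has angle $\pi/4$ at its two ends.

\begin{lemma}\label{Lem.koch}
Let $g$ be small. For every segment of length $\ell\le n$, there is a random curve in its diamond, joining its ends, whose expected $g$-weight is at most $Cn^{1-cg^{4/3}+2g^2}$.
\end{lemma}

\begin{proof}
Let $\theta=\e g^{2/3}$ for a small constant $\e$, and let $\rho=1/(3+2\cos\theta)$. Then $1\le5\rho\le1+\theta^2$. To \emph{refine} a segment $I$ of length $l$, replace it by a polygonal line of five segments of length $\rho l$ with the same ends, making angles $0,\pm\theta,0,\mp\theta,0$ with $I$. There are two choices of sign. Denote the two possible middle children by $I^+$ and $I^-$. They are parallel to $I$, on opposite sides of it, at distance $h=\rho l\sin\theta$.

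For small $\theta$, the diamonds of the children have disjoint interiors and lie in the diamond of $I$. The $h$-neighborhoods of $I^\pm$ lie in the interior of that diamond as well. All descendants of a child of $I$ stay within $h(\rho+\rho^2+\cdots)\le0.3h$ of that child. Define
$$U_I^\pm:=\{(y,t):{\rm dist}(y,I^\pm)\le h/2,\ h/20\le t\le h/10\},$$
and choose the sign for which $W(U_I^\pm)$ is smaller. Starting from the given segment, refine all segments in this way as long as $h\ge20$. This takes $J\ge\log_5(\theta\ell)-C$ generations and produces a curve $\Gamma$.

Fix a possible outcome $\sigma$ of all the choices, so that all segments become deterministic. The corresponding sets $U_I^\pm$ are pairwise disjoint: within a generation they lie over different diamonds or on different sides of $I$, and different generations use disjoint ranges of $t$. The event $E_\sigma$ that $\sigma$ occurs is thus an intersection of independent events $\{W(U_I^{\rm chosen})<W(U_I^{\rm rejected})\}$, each of probability $1/2$.

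Let $x$ be a point on the curve given by $\sigma$. By the geometry above, $B(x,h/10)$ misses the $h/2$-neighborhood of the rejected middle child of $I$, whether or not $x$ descends from $I$. Hence $\Cov(\psi(x),W(U_I^{\rm rejected}))=0$. Since $k\ge0$, we have $\Cov(\psi(x),W(U_I^{\rm chosen}))\ge0$. If $x$ descends from the middle child of $I$, then $B(x,h/10)$ lies in the $h/2$-neighborhood of that child, and
$$\frac{\Cov(\psi(x),W(U_I^{\rm chosen}))}{\big(\Var\, W(U_I^{\rm chosen})\big)^{1/2}}\ge\frac{ch^{3/2}}{(lh^2)^{1/2}}\ge c\sqrt\theta .$$
Let $\gamma\in\{g,2g\}$. Tilting by $e^{\gamma\psi(x)}$ shifts each $W(U)$ by $\gamma\Cov(\psi(x),W(U))$ and preserves independence. Therefore
$$\E\big[e^{\gamma\psi(x)}1_{E_\sigma}\big]\le n^{\gamma^2/2}\,\P(E_\sigma)\,(1-cg\sqrt\theta)^{m(x)},$$
where $m(x)$ is the number of generations in which $x$ descends from a middle child. Integrating over the $5^J$ final segments and summing over $\sigma$, we obtain
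$$\E\int_\Gamma e^{\gamma\psi}\le n^{2g^2}\ell\,\rho^J(5-cg\sqrt\theta)^J\le n^{2g^2}\ell\exp\big\{J(\e^2-c\sqrt\e/5)g^{4/3}\big\}.$$
For small $\e$ this is at most $Cn^{2g^2}\ell\,(\theta\ell)^{-cg^{4/3}}$. The lemma follows, since $\theta^{-g^{4/3}}$ is bounded and $\ell\le n$.
\end{proof}

\begin{prop}\label{Prop.diam}
Let $\Delta_g$ be the diameter of $[0,n]^2$ for the $g$-weight of curves in $[0,n]^2$. There is $c_1>0$ such that $\E\Delta_g\le Cn^{1-2c_1g^{4/3}}$ for all small $g$ and all $n\ge2$.
\end{prop}

\begin{proof}
At level $i$, divide $[0,n]^2$ into $4^i$ equal squares. Let $i_0=\lceil\frac c4g^{4/3}\log_2n\rceil$, with $c$ from Lemma~\ref{Lem.koch}. Join the centers of adjacent squares of level $i_0$ by the curves of that lemma. Their total expected $g$-weight is at most $Cn^{1-cg^{4/3}/2+2g^2}$.

For $i>i_0$, join each center of level $i$ to the center of its parent by a segment. By Jensen's inequality, the $g$-weight of this segment has fourth moment at most $C(2^{-i}n)^4n^{32g^2}$. So the largest of the $4^i$ weights at level $i$ has expectation at most $C2^{-i/2}n^{1+8g^2}$. The sum over $i>i_0$ is at most $Cn^{1-cg^{4/3}/8+8g^2}$. Every point is joined to a center of level $i_0$ using one segment of each level $i>i_0$. Since $g^2=o(g^{4/3})$, the proposition follows.
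\end{proof}

\subsection{The length of geodesics}

\begin{prop}\label{Prop.high}
There exist $\gamma_0,\alpha_1>0$ with the following property. For each $\delta>0$ there is $c(\delta)>0$ such that, for large $n$, with probability at least $1-\delta$,
$$|P|\ge c(\delta)\,n^{1+\alpha_1\gamma^{4/3}}$$
for all $\gamma\in(0,\gamma_0]$ and all $\gamma$-geodesics $P$ of $\eta$ in $V_n$ with $\|P\|\ge n/10$.
\end{prop}

\begin{proof}
Let $\mathcal G$ be the set of powers of two $g\le\gamma_0$ with $g^{4/3}\log n\ge1$. It has $O(\log\log n)$ elements, and $\sum_{g\in\mathcal G}n^{-c_1g^{4/3}}\le C$. By Proposition~\ref{Prop.diam} and Markov's inequality, with probability at least $1-\delta/2$,
$$\Delta_g\le C\delta^{-1}n^{1-c_1g^{4/3}}\quad\mbox{for all }g\in\mathcal G .$$
Let $\e$ be a small constant. At a further cost $o(1)$ in probability, we may assume the conclusions of Lemma~\ref{Lem.couple}(a),(b), and that of Proposition~\ref{Prop.short} with $\kappa=1/10$ and $\tau=\e g^{2/3}$ for every $g\in\mathcal G$.

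Given $\gamma$, let $g$ be the power of two with $g\le\beta\gamma<2g$. If $g\notin\mathcal G$, then $n^{\gamma^{4/3}}$ is bounded and $|P|\ge n/10$ suffices. Otherwise, bound $e^{-\gamma Z}\sum_{v\in P}e^{\gamma\eta(v)}$ from below by Proposition~\ref{Prop.short}(a), and from above by the geodesic property and \eqref{Eq.lattice}. This gives
$$cn\,e^{-2g\mathcal R(P)}\le Ce^{CgL_n}\Delta_g .$$
Note that $gL_n=(g^{3/2}\log n)^{2/3}\le1+g^{3/2}\log n$. Taking logarithms, we get
$$C\e^{-3/2}\log\frac{|P|}{\|P\|}\ge\big(c_1-C\sqrt\e-Cg^{1/6}\big)g^{4/3}\log n-C(\delta).$$
Choose $\e$ and $\gamma_0$ so that the bracket is at least $c_1/2$.
\end{proof}

\section{From one scale to all distances}\label{Sect.renorm}

\subsection{Proof of Theorem~\ref{Thm.tail}}

Take $\gamma_0,\alpha_1$ from Proposition~\ref{Prop.high}, then $\alpha_0$ from Proposition~\ref{Prop.low}, and set $\alpha_*=\min\{\alpha_0,\alpha_1,1/2\}$. Let $\delta$ be a small universal constant. We may assume that $n$ exceeds a constant depending on $\delta$, since otherwise $|P|\ge\|P\|$ suffices. We may also assume that $r\le2N$, so that $3n\le N$. By Lemma~\ref{Lem.compare}(a), it is enough to bound the probability by $CN^2e^{-2r/n}$ for the field $\eta$.

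For $z\in n\Z^2\cap V_N$, call $z+[0,n)^2$ a \emph{cell}. Choose a square $\Lambda_z\subseteq V_N$ of side length $3n$ which contains $V_N\cap(z+[-n,2n]^2)$. Call the cell \emph{good} if, for all $\gamma\in(0,\infty]$, every $\gamma$-geodesic $P'$ in $\Lambda_z$ with $\|P'\|\ge n$ has $|P'|\ge c'n^{1+\alpha(\gamma)}$. This event belongs to $\F_{\Lambda_z}$. By Propositions~\ref{Prop.low} and \ref{Prop.high}, it has probability at least $1-\delta$ for a suitable $c'=c'(\delta)$. The cells fall into $49$ classes according to $z/n$ modulo $7$, and within each class the squares $\Lambda_z$ are disjoint.

There are at most $(N+1)^2C^m$ connected sets of $m$ cells. If at least half of the cells in such a set are bad, then at least $m/98$ bad ones lie in one class. By Lemma~\ref{Lem.decouple}, this has probability at most $2^m\delta^{cm/98}$. For small $\delta$, the probability that it happens for some connected set with $m\ge r/(2n)$ is therefore at most
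$$(N+1)^2\sum_{m\ge r/(2n)}e^{-4m}\le CN^2e^{-2r/n}.$$

Suppose that it does not happen, and let $P$ be a $\gamma$-geodesic in $V_N$ with $\|P\|\ge r$. It visits a connected set of $m\ge\|P\|/(2n)$ cells. Hence it visits at least $m/98$ good cells of one class. From a vertex in such a cell, follow $P$ in a suitable direction until it reaches $\ell^\infty$-distance $n$ from that vertex. This sub-path lies in $\Lambda_z\subseteq V_N$, so it is a $\gamma$-geodesic in $\Lambda_z$. These sub-paths are disjoint, and thus
$$|P|\ge\frac m{98}\,c'n^{1+\alpha(\gamma)}\ge c\,\|P\|\,n^{\alpha(\gamma)}.\eqno\qed$$

\subsection{Straight geodesics}

\begin{prop}\label{Prop.straight}
Fix $\gamma\in(0,\infty]$. With probability tending to $1$, some horizontal segment with $\ell=\lfloor\log N/(\log\log N)^3\rfloor$ vertices is a $\gamma$-geodesic of $\eta_N$ in $V_N$.
\end{prop}

\begin{proof}
Let $I$ be such a segment and let $x\in I$. By \v Sid\'ak's inequality, with probability at least $(\log\ell)^{-C\ell}$ we have $|\eta(v)-\eta(x)|\le1$ for all $v$ in or adjacent to $I$. Lower the field on $I$ by $3+\gamma^{-1}\log\ell$. Then every vertex $v\notin I$ adjacent to $I$ has $\eta(v)>F_{1/\gamma}(I)$, and this property makes $I$ a $\gamma$-geodesic. By \eqref{Eq.CM}, the property has probability at least $e^{-C(\gamma)\ell\log^2\ell}=N^{-o(1)}$. It depends only on the differences in a square of side length $\ell+1$, and $V_N$ contains $N$ disjoint such squares. Apply Lemma~\ref{Lem.decouple} to the complementary events, and then Lemma~\ref{Lem.compare}(a).
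\end{proof}

\section{Log-correlated fields in every dimension}\label{Sect.highd}

In this section $\gamma\in(0,\infty)$ is fixed, and $\chi=\gamma Q(\gamma)$.

\subsection{The planar distance exponent}\label{Sect.Q}

We use three known facts about the planar model with parameter $\xi=\gamma$. Constants in this subsection may depend on $\gamma$. Write $\mathbb A(z;r,r')$ for the annulus with center $z$ and radii $r<r'$, and $\mathsf h_r(z)$ for the circle average of $\mathsf h$.

\begin{itemize}
\item[(F1)] There is $Q(\gamma)>0$ such that, for every fixed rectangle, the infimum of $\int_\Gamma e^{\gamma\mathsf h^*_\delta}$ over curves in it joining its short sides is $\delta^{1-\chi+o(1)}$ in probability as $\delta\to0$ \cite[Proposition 1.1 and Section 4]{DGw23a}.

\item[(F2)] The LQG metric $D_{\mathsf h}$ is a measurable function of $\mathsf h$ and is a lower semicontinuous length metric \cite{GM21,DGw23b}. In particular, disjoint compact sets are at positive distance. The distance around $\mathbb A(z;2r,5r/2)$ exceeds $Mr^\chi e^{\gamma\mathsf h_r(z)}$ with a probability that decays faster than every power of $M$, uniformly in $z$ and $r$ \cite[Proposition 1.8]{Pf21}.

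\item[(F3)] Let $G(z,r)$ be the event that the distance around $\mathbb A(z;3r/4,7r/8)$ is smaller than the distance across $\mathbb A(z;r/2,5r/8)$. Its probability is a positive constant \cite[proof of Lemma 3.1]{FG22}. By the near-independence of concentric annuli \cite[Lemma 3.1]{GM20}, the probability that $G(z,r)$ fails for all $r\in[10\delta,\sqrt\delta]$ is at most $C\delta^c$.
\end{itemize}

The next proof follows the length--area argument behind Besicovitch's inequality, with a gain from (F3).

\begin{lemma}\label{Lem.chi}
For every $\gamma\in(0,\infty)$, we have $\chi<1$.
\end{lemma}

\begin{proof}
Write $D=D_{\mathsf h}$, $D'=D_{-\mathsf h}$ and $\mathbb D=B(0,1)$. For a closed square $S$ of the grid $\delta\Z^2$, with center $z_S$, put $t(S)=D(\mathbb D,S)$. Let $\ell_S$ and $\ell'_S$ be the $D$- and $D'$-distances around $\mathbb A(z_S;2\delta,5\delta/2)$. Let $t_*=D(\mathbb D,\partial B(0,2))$, and let $t'_*$ be the $D'$-distance between the two sets $\{z\in B(0,3):\pm z_1\ge1/2\}$. Both are positive and do not depend on $\delta$.

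For $0<t<t_*$, the union $\mathcal K_t$ of the squares with $t(S)<t$ is connected, contains $\mathbb D$, and lies in $B(0,2+2\delta)$. Call such a square \emph{exposed at time $t$} if it meets the boundary of the unbounded component of $\R^2\setminus\mathcal K_t$. This boundary is connected and surrounds $\mathbb D$. Loops around the annuli of two touching squares intersect, since their inner discs overlap and neither loop can surround the other. Consequently,
\begin{equation}\label{Eq.cut}
\sum_{S\text{ exposed at time }t}\ell'_S\ge t'_* .
\end{equation}
If $t>t(S)+\ell_S$, then a loop surrounding $S$ lies in $\mathcal K_t$, and $S$ is not exposed. So $S$ is exposed for a duration of at most $\ell_S$. Integrating \eqref{Eq.cut} over $t$ gives
\begin{equation}\label{Eq.area}
t_*t'_*\le\sum_{S\in\mathcal S}\ell_S\ell'_S,
\end{equation}
where $\mathcal S$ is the set of squares that are exposed at some time.

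Suppose that $\|z_S\|>1+\sqrt\delta$ and that $G(z_S,r)$ occurs for some $r\in[10\delta,\sqrt\delta]$. A path from $\mathbb D$ to $S$ meets the short loop in the outer annulus and then crosses the inner annulus. Hence the whole loop is at distance less than $t(S)$ from $\mathbb D$, and $S\notin\mathcal S$. Squares with $\|z_S\|<1-\sqrt\delta$ are never exposed either. By (F3), $\E|\mathcal S|\le C\delta^{-2+3b}$ for some $b>0$. So $|\mathcal S|\le\delta^{-2+2b}$ with probability tending to $1$.

Apply (F2) to $\mathsf h$ and to $-\mathsf h$. The circle averages cancel in the product, so with probability tending to $1$ we have $\ell_S\ell'_S\le\delta^{2\chi-b}$ for all $S\subseteq B(0,3)$. Then \eqref{Eq.area} gives $t_*t'_*\le\delta^{2\chi-2+b}$. Letting $\delta\to0$, we conclude that $\chi\le1-b/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm.highd}}

For a vertex $x$, let $m(x)$ be the maximum of $\psi_{r,N}(x)$ over integers $1\le r\le N$.

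\begin{lemma}\label{Lem.connect}
Let $\e>0$. With probability tending to $1$, any two distinct vertices $x,y$ of $[0,N]^d$ are joined by a lattice path $P$ in $[0,N]^d$ with
$$\sum_{v\in P}e^{\gamma\psi_{1,N}(v)}\le N^{\chi+\e}e^{\gamma(m(x)\vee m(y))}.$$
\end{lemma}

\begin{proof}
Fix a small $\zeta>0$. Let $B$ be a disc of radius $r\in[N^{2\zeta},N]$ in a two-dimensional plane, and put $s=rN^{-\zeta}$. By (F1) and Lemma~\ref{Lem.couple}(c), a given $3s\times s$ rectangle in this plane is crossed in the long direction by a curve with $\int e^{\gamma\psi_{1,s}}\le s^{\chi+\zeta}$, with probability tending to $1$. Such events are independent for rectangles at distance more than $2s$.

Apply the Peierls argument to the horizontal and vertical rectangles on a grid of mesh $s$. Except with probability $Ce^{-cN^\zeta}$, the disc $B$ contains a connected union $\mathcal N_B$ of such crossings which includes a circuit around $\frac12B$ inside $\frac34B$, and a curve from $\frac14B$ to the complement of $\frac9{10}B$. Here the dilations are concentric. There are at most $CN^{2\zeta}$ rectangles, and $\chi>0$, so
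$$\int_{\mathcal N_B}e^{\gamma\psi_{1,s}}\le CN^{\chi+3\zeta}.$$

For each pair $x,y$, fix a plane containing $x$, $y$ and the center $o$ of the cube. In it take the discs with center $x+t(o-x)$ and radius $tN/2$, for $t=(1-c)^i$, $i\ge0$, as long as the radius is at least $N^{2\zeta}$. Do the same for $y$. These discs lie in the cube by convexity, and the two chains share their first disc. There are polynomially many discs in total, so w.o.p.\ all the sets $\mathcal N_B$ exist. If $c=c(d)$ is small, the radial curve of each disc meets the circuit of the next. Adding two segments of length at most $CN^{2\zeta}$, we obtain a curve from $x$ to $y$.

For $z$ in a disc of radius $r$ in the chain of $x$, the difference $\psi_{s,N}(z)-\psi_{\lceil r\rceil,N}(x)$ has variance at most $\zeta\log N+C$. For $\|z-x\|\le CN^{2\zeta}$, the difference $\psi_{1,N}(z)-\psi_{1,N}(x)$ has variance at most $C\zeta\log N+C$. By the inequalities of Dudley and Borell--Tsirelson on unit cubes and a union bound, with probability tending to $1$ all these differences are at most $C\sqrt\zeta\log N$. Hence the integral of $e^{\gamma\psi_{1,N}}$ along the curve is at most
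$$N^{\chi+3\zeta+C\gamma\sqrt\zeta+o(1)}e^{\gamma(m(x)\vee m(y))}.$$
Take $\zeta$ small and use \eqref{Eq.lattice}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm.highd}]
By Lemma~\ref{Lem.chi}, $\alpha>0$. We work on the events of Lemma~\ref{Lem.connect} with $\e=(1-\chi)/2$, and of Proposition~\ref{Prop.short} with $n=N$, $\tau=\sqrt\alpha$ and $\kappa/4$ in place of $\kappa$. We also assume that $\max|\varphi_N-\psi_{1,N}|=o(\log N)$.

Suppose that a $\gamma$-geodesic $P$ of $\varphi_N$ has $\|P\|\ge\kappa N$ and $|P|\le N^{1+\alpha}$. For large $N$, every sub-path $P'$ with $\|P'\|\ge\kappa N/4$ then satisfies $\mathcal R(P')\le C\alpha^{1/4}\log N$, where $C$ depends only on $d$ and $k$. From each endpoint, follow $P$ until it first reaches distance at least $\kappa N/4$ from that endpoint. By Proposition~\ref{Prop.short}(b), these two sub-paths contain vertices $x$ and $y$ with
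$$m(x)\vee m(y)\le C\alpha^{1/4}\log N .$$
We have $\|x-y\|\ge\kappa N/4$, and the part of $P$ between $x$ and $y$ is a geodesic of $\varphi_N$. Proposition~\ref{Prop.short}(a) bounds its weight from below, and Lemma~\ref{Lem.connect} bounds it from above. This gives
$$N^{1-C\gamma\alpha^{1/4}-o(1)}\le N^{(1+\chi)/2+C\gamma\alpha^{1/4}+o(1)}.$$
If $c_d$ is small, then $4C\gamma\alpha^{1/4}<1-\chi$, and the inequality fails for large $N$.
\end{proof}

\end{document}
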